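\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fL}{\mathfrak L}
\newcommand{\mb}{\overline m}
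\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\noid}{\smallskip\noindent$\diamond$~}

\begin{document}

\title[Eigenvalue multiplicities in arbitrary genus]{Bounds on eigenvalue multiplicities for orientable surfaces of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On spheres and simply connected plane domains, the $k$th eigenvalue of a Schr\"odinger operator has multiplicity at most $2k-3$ for $k\ge3$. Chen, Long and Zhang recently replaced this bound by the optimal one, $k$. In positive genus the known bounds still grow like $2k$.

We prove that $\mult(\lambda_k)\le k+16b+C\gamma\log(2+k/\gamma)$ on every compact orientable surface of genus $\gamma\ge1$ with $b\ge0$ boundary components, under Dirichlet, Neumann or Robin conditions (Sections 2--4). The leading term is optimal in every genus. We also construct operators on closed surfaces with $\mult(\lambda_k)\ge k+\gamma^{1-o(1)}$, for all $k\ge2$ (Section 5). In particular, the largest multiplicity of $\lambda_2$ among Schr\"odinger operators is $\gamma^{1-o(1)}$, and not of the order $\sqrt\gamma$ predicted by Colin de Verdi\`ere.
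\end{abstract}

\maketitle

\section{Introduction and Survey of Earlier Results}

\subsection{Introduction}

Let $M$ be a compact, connected, oriented Riemannian surface of genus $\gamma$, with $b\ge0$ boundary components. We study the eigenvalues $\lambda_1<\lambda_2\le\lambda_3\le\cdots$ of $-\Delta+V$ on $M$. The metric and the real potential $V$ are $C^\infty$. Each boundary component carries either the Dirichlet condition or a Robin condition $\partial_\nu u=hu$. Here $\nu$ is the inward unit normal, $h$ is smooth, and $h=0$ gives the Neumann condition.

For $k\ge3$, B\'erard and Helffer \cite{BH} prove that $\mult(\lambda_k)\le 2k-3$ on spheres and simply connected plane domains, and that $\mult(\lambda_k)\le2k-2$ on all smooth bounded plane domains. Chen, Long and Zhang \cite{CLZ} have since shown that the optimal bound in genus zero is $k$. We show that the leading term is $k$ in every genus.

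\begin{theorem}\label{T-up}
There is an absolute constant $C$ such that, if $\gamma\ge1$, then for all $k\ge1$,
\[
\mult(\lambda_k)\le k+16\,b+C\,\gamma\log\big(2+k/\gamma\big).
\]
\end{theorem}

Let $\mb(\gamma,k)$ be the largest value of $\mult(\lambda_k)$ over all metrics and potentials on the closed orientable surface of genus $\gamma$.

\begin{theorem}\label{T-low}\leavevmode
\begin{enumerate}[(i)]
\item For all $\gamma\ge0$ and $k\ge4$, \ $\mb(\gamma,k)\ge k-1+\min\{\lfloor\gamma/10\rfloor,\,k-1\}$.
\item There are absolute constants $C$ and $\gamma_0$ such that, for all $\gamma\ge\gamma_0$ and $k\ge2$,
\[
\mb(\gamma,k)\ge k-2+\gamma\exp\big(-C\sqrt{\log\gamma\,\log\log\gamma}\,\big).
\]
\end{enumerate}
\end{theorem}

\begin{corollary}
For each $\gamma\ge1$, $\mb(\gamma,k)/k\to1$ as $k\to\infty$. For each $k\ge2$, $\mb(\gamma,k)=\gamma^{1-o(1)}$ as $\gamma\to\infty$.
\end{corollary}

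\begin{remarks}\leavevmode
\begin{enumerate}
\item Theorem~\ref{T-low}\,(i) shows that a term linear in $\gamma$ is needed in Theorem~\ref{T-up}. We have not been able to remove the logarithm, nor to treat non-orientable surfaces; see Section~\ref{S-fr}.
\item For $\gamma=0$ our proof gives $\mult(\lambda_k)\le k+16b+14$, which is weaker than \cite{CLZ}.
\item The examples in Theorem~\ref{T-low} have a potential. We claim no lower bound for $V=0$.
\end{enumerate}
\end{remarks}

Section~\ref{S-pre} introduces \emph{marked operators}, whose zero modes may have poles. Section~\ref{S-mou} studies their Moutard transformations. Theorem~\ref{T-up} is proved in Section~\ref{S-up}, and Theorem~\ref{T-low} in Section~\ref{S-low}.

\subsection{Survey of earlier results}

The subject begins with Cheng \cite{Ch}. Table~\ref{Tab} lists the main later bounds for closed orientable surfaces. For plane domains see \cite{Na,HMN,BH,CLZ}. For surfaces of positive genus with boundary see Berdnikov \cite{Berd}, whose bounds also have leading term $2k$.

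\begin{table}[ht]
\centering
\begin{tabular}{|c|l|l|}
\hline
genus & $\mult(\lambda_k)\le$ & reference\\
\hline
$0$ & $2k-1$ & Besson \cite{Bes}, Nadirashvili \cite{Na}\\
 & $2k-3\quad(k\ge3)$ & \cite{HHN}, see also \cite{BH}\\
 & $k\quad(k\ge3)$ & Chen, Long and Zhang \cite{CLZ}\\
\hline
$1$ & $2k+2$ & Nadirashvili \cite{Na}\\
\hline
$\gamma\ge2$ & $2k+4\gamma-3$ & Nadirashvili \cite{Na}\\
 & $2\gamma+3\quad(k=2)$ & S\'evennec \cite{Se}\\
\hline
\end{tabular}
\smallskip
\caption{Upper bounds, with eigenvalues labeled from $1$.}\label{Tab}
\end{table}

Colin de Verdi\`ere \cite{CdV} proved that $\mb(\gamma,2)$ is at least the chromatic number of the surface minus one, a quantity of order $\sqrt\gamma$, and conjectured equality. Fortier Bourque, Gruda-Mediavilla, Petri and Pineault \cite{FGPP} found hyperbolic counterexamples in genus $10$, $17$ and $37$. They asked whether the order $\sqrt\gamma$ is nevertheless correct for the Laplacian. Theorem~\ref{T-low}\,(ii) shows that it is not correct for Schr\"odinger operators.

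The proof of Theorem~\ref{T-up} has the following ingredients.
\begin{enumerate}[(i)]
\item The \emph{stream function} $W$ of two eigenfunctions $u,v$, defined by $dW=u*dv-v*du$.
\item The double Moutard transformation $V\mapsto V-2\Delta\log W$, see \cite{TT}. It concentrates negative directions at the global minima of $W$.
\item A comparison of Morse indices under this transformation, valid in any genus.
\item A Borsuk--Ulam argument, which produces many new minima while preserving the points of concentration already obtained.
\end{enumerate}
The use of (i) and (ii) to bound multiplicities is due to \cite{CLZ}. So are the test functions in Lemma~\ref{L-lim} and the use of the measures $e^{tW}dA$ in Proposition~\ref{P-top}. Borsuk--Ulam arguments were brought to the subject by S\'evennec \cite{Se}.

On the sphere every pair of eigenfunctions has a stream function, and the transformation preserves the index and the multiplicity. In positive genus $u*dv-v*du$ has periods, and both facts fail. Each transformation then costs $O(\gamma)$, so that only a few can be afforded. Ingredients (iii) and (iv), and the marked operators which allow us to iterate them, are the new part of the argument.

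\section{Prerequisites on Marked Operators}\label{S-pre}

\subsection{Definitions and notation}

All functions are real. We write $dA$ for the area form, $*$ for the Hodge star, $L=-\Delta+V$, and
\[
\omega(\varphi,\psi)=\varphi*d\psi-\psi*d\varphi,\qquad\text{so that}\qquad d\omega(\varphi,\psi)=(\psi L\varphi-\varphi L\psi)\,dA.
\]
If $\varphi$ and $\psi$ satisfy the boundary condition, the pull-back of $\omega(\varphi,\psi)$ to $\partial M$ vanishes.

At each interior point $x$ we fix a positively oriented conformal coordinate $z=\rho e^{i\theta}$. For $n\in\mathbb Z$, let $\cS^n$ be the space of germs, on punctured neighborhoods of $x$, of functions $\rho^na(\rho,\theta)$ with $a$ smooth up to $\rho=0$. Let $\cS=\bigcup_n\cS^n$. The \emph{order} of $\varphi\in\cS$ is the largest $n$ such that $\varphi\in\cS^n$, and its \emph{profile} is then $a(0,\cdot)$.

A solution of $|\Delta\varphi|\le C\rho^{-1}|\varphi|$ which vanishes to infinite order at $x$ is zero near $x$ \cite[Theorem 17.2.6]{Ho}. Hence, if $V\in\cS^{-1}$, a nonzero solution $\varphi\in\cS$ of $L\varphi=0$ has a finite order $n$. Its profile satisfies $a''+n^2a=0$.

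\begin{definition}\label{D-mark}
A \emph{marked operator} $\fL$ consists of
\begin{itemize}
\item a finite set $X$ of interior points, with an integer $d_x\ge1$ for each $x\in X$;
\item an operator $L=-\Delta+V$ with a boundary condition as above, where $V$ is smooth on $M\setminus X$ and $V\in\cS^{-1}$ at each $x\in X$;
\item for each $x\in X$, a vector space $\cL_x\subset\cS^{-d_x}$ of germs of solutions of $L\varphi=0$, such that $\omega(\varphi,\psi)$ has a primitive in $\cS$ for all $\varphi,\psi\in\cL_x$.
\end{itemize}
The \emph{weight} of $\fL$ is $w(\fL)=\sum_{x\in X}(2d_x-1)$.
\end{definition}

At an interior point $x\notin X$ we let $d_x=0$, and we let $\cL_x$ be the space of germs of smooth solutions. It has the properties listed in the third item.

Let $\cD(\fL)$ be the space of smooth functions on $M\setminus X$ which satisfy the boundary condition and whose germ at each $x\in X$ lies in $\cL_x$. For $F,G\in\cD(\fL)$ the function $LG$ vanishes near $X$, and we let
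\[
B(F,G)=\int_MF\,LG\,dA.
\]
This form is symmetric, because $\omega(F,G)$ has no period around the points of $X$. The \emph{index} $\ind\fL$ is the supremum of the dimensions of the subspaces on which $B$ is negative definite. The \emph{kernel} is $\cK(\fL)=\{F\in\cD(\fL)\mid LF=0\}$. When $X=\emptyset$, these are the number of negative eigenvalues and the usual kernel.

\subsection{Local structure near a marked point}

Let $\varphi,\psi\in\cL_x$ have orders $n,n'$ and profiles $a,\tilde a$. Let $S\in\cS$ be a primitive of $\omega(\varphi,\psi)$. Since $*d\rho=\rho\,d\theta$ and $*d\theta=-d\rho/\rho$,
\begin{equation}\label{E-S}
\partial_\theta S=\rho^{n+n'}\big((n'-n)a\tilde a+O(\rho)\big),\qquad
\rho\,\partial_\rho S=\rho^{n+n'}\big(a'\tilde a-a\tilde a'+O(\rho)\big).
\end{equation}
It follows that
\begin{equation}\label{E-S2}
S\in\cS^{\min(0,\,n+n')},\qquad\text{and}\qquad S\in\R+\cS^{n+n'}\ \text{ if }n+n'\ge1.
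\end{equation}

\begin{lemma}\label{L-codim}
The germs of order $>d_x$ form a subspace of codimension at most $2d_x+1$ in $\cL_x$.
\end{lemma}

\begin{proof}
The profiles of order $n$ span a space of dimension at most $2$, and at most $1$ if $n=0$. It therefore suffices to show that two orders $n$ and $n'=-n\ne0$ cannot both occur. If they did, then $S\in\cS^0$, so that $\rho\,\partial_\rho S\to0$. By \eqref{E-S} this gives $a'\tilde a=a\tilde a'$, that is, $\tilde a=ca$ with $c\ne0$. Then $\partial_\theta S(0,\cdot)=-2nca^2$ has nonzero mean, which is absurd.
\end{proof}

\subsection{Admissible pairs and stream functions}

For $\varphi,\psi\in\cK(\fL)$, the closed form $\omega(\varphi,\psi)$ has no period around the points of $X$ or the components of $\partial M$. It is therefore exact on $M\setminus X$ if and only if its periods along $2\gamma$ fixed closed curves vanish. As in \cite{BH}, $\breve\varphi$ denotes $\partial_\nu\varphi$ on a Dirichlet component and the restriction of $\varphi$ on a Robin component.

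\begin{definition}
A pair $(u,v)$ of linearly independent elements of $\cK(\fL)$ is \emph{admissible} if
\begin{enumerate}[({A}1)]
\item at each $x\in X$, some nonzero linear combination of $u$ and $v$ has order $>d_x$;
\item $\omega(u,v)$ is exact on $M\setminus X$;
\item the integral of $\breve u\,d\breve v-\breve v\,d\breve u$ over each component of $\partial M$ is zero.
\end{enumerate}
A \emph{stream function} of the pair is a primitive $W$ of $\omega(u,v)$.
\end{definition}

Note that the property in (A1) holds automatically at interior points $x\notin X$.

\begin{lemma}\label{L-W}
Let $W$ be a stream function of an admissible pair $(u,v)$.
\begin{enumerate}[(i)]
\item At each interior point, $W\in\R+\cS^1$. In particular, $W$ is continuous on $M$.
\item The global minima and maxima of $W$ are interior points, and are finite in number.
\item At a global minimum $y$, all nonzero combinations of $u$ and $v$ have the same order $\ell_y>d_y$, and $W-W(y)\in\rho^{2\ell_y}(c+\cS^1)$ for some $c>0$.
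\end{enumerate}
\end{lemma}

\begin{proof}
A change of basis of $\operatorname{span}\{u,v\}$ multiplies $dW$ by a nonzero constant. At an interior point $x$, choose a basis with orders $n\le n'$ such that either $n<n'$, or $n=n'$ and the profiles $a,\tilde a$ are independent. Then $n'>d_x$ and $n\ge-d_x$, so that $n+n'\ge1$. Assertion~(i) follows from \eqref{E-S2}.

By \eqref{E-S}, $W-W(x)=\rho^{n+n'}(\sigma(\theta)+O(\rho))$, where $\sigma'=(n'-n)a\tilde a$ and $(n+n')\sigma=a'\tilde a-a\tilde a'$. If $n<n'$, then $|n|<n'$, so $\sigma$ has mean zero. It is not constant, hence it changes sign, and $x$ is not a local extremum. If $n=n'$, then $\sigma$ is a nonzero constant. This proves Assertion~(iii), and shows that interior extrema are isolated.

The function $W$ is constant on each component $\Gamma$ of $\partial M$. Let $s$ be arc length on $\Gamma$, let $t$ be the distance to $\Gamma$, and let $j=\breve u\,\partial_s\breve v-\breve v\,\partial_s\breve u$. Up to a fixed sign, $\partial_tW=j+O(t)$ in the Robin case, and $\partial_tW=t^2j+O(t^3)$ in the Dirichlet case. If $j\equiv0$, some nonzero combination of $u$ and $v$ has zero Cauchy data on an arc, contrary to unique continuation. By (A3), $j$ thus takes both signs, so $W$ takes values on both sides of $W|_\Gamma$. Assertion~(ii) follows by compactness.
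\end{proof}

\section{Moutard Transformations in Arbitrary Genus}\label{S-mou}

\subsection{The basic identities}

Let $Lu=Lv=0$ and $dW=\omega(u,v)$ on an open set where $W>0$. Put
\[
L'=L-2\Delta\log W,\qquad u'=u/W,\qquad v'=v/W.
\]
For arbitrary smooth functions $F,\alpha,\beta$, define
\begin{equation}\label{E-def}
\left\{
\begin{aligned}
&G=T_W(F,\alpha,\beta):=F+\alpha u'+\beta v',\\
&e_1=d\alpha-\omega(v,F),\qquad e_2=d\beta-\omega(F,u),\qquad E=u'e_1+v'e_2.
\end{aligned}\right.
\end{equation}
The classical transformation is the case $LF=0$, $e_1=e_2=0$. The quantities $G$, $E$ and $e_1\wedge e_2$ are unchanged if $(u,v)$ undergoes a unimodular change of basis and $(\alpha,\beta)$ the dual change.

\begin{lemma}\label{L-id}
We have $L'u'=L'v'=0$, and
\begin{align}
dG&=dF-F\,dW/W+\alpha\,du'+\beta\,dv'+E,\label{E-dG}\\
L'G&=LF-\ip{e_1}{du'}-\ip{e_2}{dv'}-\dv E,\label{E-LG}\\
\omega(u',G)&=-d(\beta/W)+e_2/W+u'*E,\qquad
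\omega(v',G)=d(\alpha/W)-e_1/W+v'*E.\label{E-oG}
\end{align}
If $e_1=e_2=0$ for two triples $(F,\alpha,\beta)$ and $(\tilde F,\tilde\alpha,\tilde\beta)$, then
\begin{equation}\label{E-oo}
\omega(G,\tilde G)=\omega(F,\tilde F)+d\big((\tilde\alpha\beta-\alpha\tilde\beta)/W\big).
\end{equation}
\end{lemma}

\begin{proof}
From $*dW=v\,du-u\,dv$ we get $\Delta W\,dA=-2\,du\wedge dv$, and then $2\ip{du}{dW}=u\Delta W$ and $2\ip{dv}{dW}=v\Delta W$. These relations give $L'u'=L'v'=0$. Next,
\[
u\,\omega(v,F)+v\,\omega(F,u)=-F\,dW,\qquad
\ip{\omega(v,F)}{du}+\ip{\omega(F,u)}{dv}=\ip{dF}{dW}-F\Delta W.
\]
The first identity gives \eqref{E-dG}. Together, they give
\[
\ip{\omega(v,F)}{du'}+\ip{\omega(F,u)}{dv'}=\ip{dF}{d\log W}-F\Delta\log W.
\]
Taking the divergence of \eqref{E-dG} now yields \eqref{E-LG}. Formulas \eqref{E-oG} and \eqref{E-oo} follow by substituting \eqref{E-dG} and using $\omega(u',v')=dW/W^2$.
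\end{proof}

\subsection{The transform of a marked operator}

Let $(u,v)$ be an admissible pair for $\fL$. Let $W\ge0$ be a stream function, and let $Y=W^{-1}(0)$, which may be empty. The \emph{transform} $\fL_W$ is defined by the following data.
\begin{itemize}
\item The marked set is $X\cup Y$. The integers are $d'_y=\ell_y$ on $Y$ and $d'_x=d_x$ elsewhere.
\item The operator is $L'$. Dirichlet conditions are kept, and $h$ becomes $h-\partial_\nu\log W$.
\item The space $\cL'_x$ consists of the germs $T_W(\varphi,\alpha,\beta)$, where $\varphi\in\cL_x$ and $\alpha,\beta$ are primitives of $\omega(v,\varphi)$ and $\omega(\varphi,u)$.
\end{itemize}
By \eqref{E-dG}, if $F$ satisfies the old boundary condition and $E(\nu)=0$ on $\partial M$, then $G$ satisfies the new one.

\begin{lemma}\label{L-ker}
$\fL_W$ is a marked operator, and $\dim\cK(\fL_W)\ge\dim\cK(\fL)-4\gamma$.
\end{lemma}

\begin{proof}
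Let $x\in X\cup Y$. By Lemma~\ref{L-W}, $\log W\in\R\log\rho+\R+\cS^1$, so the new potential lies in $\cS^{-1}$. The elements of $\cL'_x$ are solutions by \eqref{E-LG}, and the condition on primitives follows from \eqref{E-oo}. It remains to bound the poles, using \eqref{E-S2}.

\noid If $x\notin Y$, choose the basis so that $v$ has order $>d_x$. Then $1/W$ and $\alpha$ lie in $\cS^0$, and $\beta\in\cS^{-2d_x}$. Hence $T_W(\varphi,\alpha,\beta)\in\cS^{-d_x}$.

\noid If $x\in Y$, then $u,v\in\cS^{\ell_x}$ with $\ell_x>d_x$. So $\alpha,\beta\in\cS^0$ and $u',v'\in\cS^{-\ell_x}$. Hence $T_W(\varphi,\alpha,\beta)\in\cS^{-\ell_x}$.

\smallskip
The functions $\varphi\in\cK(\fL)$ for which $\omega(v,\varphi)$ and $\omega(\varphi,u)$ are exact form a subspace of codimension at most $4\gamma$. The choice of the primitives $\alpha,\beta$ adds two dimensions, and $T_W$ maps the triples $(\varphi,\alpha,\beta)$ into $\cK(\fL_W)$. If $T_W(\varphi,\alpha,\beta)=0$, then \eqref{E-oG} gives $\alpha=c_1W$ and $\beta=c_2W$, whence $\varphi=-c_1u-c_2v$. So this map has a kernel of dimension at most $2$.
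\end{proof}

\subsection{Comparison of the indices}

\begin{lemma}\label{L-ind}
If $W>0$ on $M$, then $\ind\fL_W\le\ind\fL+4\gamma$.
\end{lemma}

\begin{proof}
The pair $(v',u')$ is admissible for $\fL_W$, with stream function $1/W$. By \eqref{E-oG}, the corresponding transformation sends $T_W(\varphi,\alpha,\beta)$ to $\varphi$ plus a combination of $u$ and $v$. So the transform of $\fL_W$ has operator $L$, and its domain is contained in $\cD(\fL)$. Exchanging the roles of $\fL$ and $\fL_W$, it therefore suffices to prove that
\begin{equation}\label{E-goal}
\ind\fL_W\ge\ind\fL-4\gamma.
\end{equation}

\smallskip\noindent\emph{Step 1. An energy identity.}
Call a pair $e=(e_1,e_2)$ of smooth $1$-forms on $M\setminus X$ \emph{tame} if it vanishes near $X$, if $e_1(\nu)=e_2(\nu)=0$ on $\partial M$, and if the pull-back of $e_2$ to $\partial M$ is zero. Let $\cA$ be the space of tame pairs of exact forms.

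Given $F\in\cD(\fL)$, we can choose $\alpha,\beta$ so that the pair $e$ in \eqref{E-def} is tame. Indeed, we take local primitives near $X$, and near $\partial M$ we take functions which vanish on $\partial M$ and have the required normal derivatives. We remain free to add any element of $\cA$ to $e$.

For any such choice, $G\in\cD(\fL_W)$. Multiply \eqref{E-LG} by $G$ and integrate the last term by parts:
\[
\int GL'G\,dA=\int G\,LF\,dA+\int e_1\wedge\omega(u',G)+e_2\wedge\omega(v',G).
\]
Now use \eqref{E-oG}, together with $de_1=v\,LF\,dA$ and $de_2=-u\,LF\,dA$. The right-hand side becomes
\[
B(F,F)+R(e)+\int d\big((\beta e_1-\alpha e_2)/W\big),\qquad
R(e):=\int|E|^2\,dA+\frac{2\,e_1\wedge e_2}{W}.
\]
Along each component of $\partial M$, the functions $\beta$ and $W$ are constant, $e_2=0$ and $e_1=d\alpha$. So the exact term integrates to zero. Denoting the form of $\fL_W$ by $B'$, we have shown that
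\begin{equation}\label{E-en}
B'(G,G)=B(F,F)+R(e).
\end{equation}

\smallskip\noindent\emph{Step 2. A space on which $R\le0$.}
Let $f=(u,v)^T$. We choose a measurable field $A$ of positive symmetric $2\times2$ matrices with
\[
\det A=1,\qquad f^TA^{-1}f\le W.
\]
Near $x\in X$, in a unimodular basis for which $v$ has order $>d_x$, we take $A=\operatorname{diag}(t,1/t)$ with $t=C\rho^{-2d_x}$. Then $f^TA^{-1}f=u^2/t+tv^2\le W$ for $C$ large and $\rho$ small. Away from $X$, we let $f$ be an eigenvector of $A$ with eigenvalue $\max\{1,|f|^2/W\}$, so that $A$ and $A^{-1}$ are bounded there.

Let $\cH$ be the Hilbert space of pairs $e$ with norm $\|e\|^2=\int|e|_A^2\,dA$, where $|e|_A^2=\sum A_{ij}\ip{e_i}{e_j}$. Let $[\cdot,\cdot]$ be the symmetric bilinear form with $[e,e]=2\int e_1\wedge e_2$. At each point, a unimodular change of basis reduces $A$ to the identity. The equations $e_2=\pm*e_1$, in this basis, define an orthogonal splitting $\cH=\cH_+\oplus\cH_-$, and $2e_1\wedge e_2=(|e_+|_A^2-|e_-|_A^2)\,dA$. By the Cauchy--Schwarz inequality, $|E|^2\le|e|_A^2/W$. Hence $R$ is continuous on $\cH$, and $R\le0$ on $\cH_-$.

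\smallskip\noindent\emph{Step 3. The subspace $\overline\cA+\cH_-$ is closed, of codimension at most $4\gamma$.}
By Stokes' theorem, $[e,e]=0$ on $\cA$. Thus $\|e_+\|=\|e_-\|$ on $\overline\cA$, and the subspace is closed. Its orthogonal complement consists of the $\eta\in\cH_+$ such that $[\eta,\cA]=0$.

For such an $\eta$, the forms $\eta_1,\eta_2$ are weakly closed. They have no periods around the points of $X$ or the components of $\partial M$, as one sees by testing with functions equal to $1$ near them. Assume that the remaining $4\gamma$ periods vanish too, so that $\eta=(d\alpha,d\beta)$. We claim that $\eta\in\overline\cA$.

Testing with $(d\tilde\alpha,0)\in\cA$, where $\tilde\alpha$ has arbitrary boundary values, shows that the trace of $\beta$ is constant on each component of $\partial M$. Near $x\in X$, in the basis of Step~2, we have $\int\rho^{-2d_x}|d\alpha|^2+\rho^{2d_x}|d\beta|^2<\infty$. Since $d_x\ge1$, Hardy's inequality gives a constant $c$ such that
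\[
\int\rho^{-2d_x-2}(\alpha-c)^2+\rho^{2d_x-2}\beta^2<\infty.
\]
Cutting off $\alpha-c$ and $\beta$ near $x$ therefore changes $\eta$ by an arbitrarily small amount in $\cH$. Finally, smooth functions with zero normal derivative are dense in $H^1$, and compactly supported ones are dense in $H^1_0$. This proves the claim. It follows that $\|\eta\|^2=[\eta,\eta]=0$, which completes Step~3.

\smallskip\noindent\emph{Step 4. Conclusion.}
Let $\cN\subset\cD(\fL)$ be a finite-dimensional space on which $B$ is negative definite. Choose a tame $e(F)$ as in Step~1, depending linearly on $F\in\cN$. On a subspace $\cN_0$ of codimension at most $4\gamma$, we have $e(F)\in\overline\cA+\cH_-$. Adding elements of $\cA$, linearly in $F$, we can make $e$ as close as we wish to a fixed linear map $\cN_0\to\cH_-$. By \eqref{E-en} and Step~2, the form $F\mapsto B'(G,G)$ is then negative definite on $\cN_0$. This proves \eqref{E-goal}.
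\end{proof}

\begin{lemma}\label{L-lim}
If $\min W=0$, then
\[
\ind\fL_W+\sum_{y\in Y}(2\ell_y-1)\le\ind\fL+4\gamma.
\]
\end{lemma}

\begin{proof}
Let $L_\eps$ and $B_\eps$ be the operator and the form of $\fL_{W+\eps}$, for $\eps>0$. By Lemma~\ref{L-ind}, it suffices to find enough negative directions for $B_\eps$ when $\eps$ is small.

\noid Let $\cN\subset\cD(\fL_W)$ be a finite-dimensional negative space. Near each $x\in X\cup Y$, write $G\in\cN$ as $T_W(\varphi_x,\alpha_x,\beta_x)$, linearly in $G$. Let $\chi_x$ be cutoff functions, equal to $1$ near $x$, with small disjoint supports. Define
\[
G_\eps=\Big(1-\sum_x\chi_x\Big)\frac{W}{W+\eps}\,G+\sum_x\chi_x\,T_{W+\eps}(\varphi_x,\alpha_x,\beta_x).
\]
Then $G_\eps\in\cD(\fL_{W+\eps})$, and $L_\eps G_\eps=0$ on a fixed neighborhood of $X\cup Y$. Moreover, $G_\eps\to G$ smoothly on compact subsets of $M\setminus(X\cup Y)$. Hence $G\mapsto B_\eps(G_\eps,G_\eps)$ is negative definite on $\cN$ for small $\eps$.

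\noid Let $y\in Y$, and let $\ell=\ell_y$ and $c$ be as in Lemma~\ref{L-W}. Put $z=\delta e^{\tau+i\theta}$, where $c\delta^{2\ell}=\eps$. As $\eps\to0$, $(W+\eps)/\eps$ tends to $1+e^{2\ell\tau}$ in $C^2$ on compact subsets of the cylinder. The contribution of $V$ is $O(\delta)$ there. For compactly supported $\zeta(\tau,\theta)$ we thus obtain
\[
B_\eps(\zeta,\zeta)\longrightarrow\iint\Big(\zeta_\tau^2+\zeta_\theta^2-\frac{2\ell^2}{\cosh^2\ell\tau}\,\zeta^2\Big)\,d\tau\,d\theta.
\]
The functions $\cos j\theta/\cosh\ell\tau$ and $\sin j\theta/\cosh\ell\tau$ are eigenfunctions of the limit operator, with eigenvalue $j^2-\ell^2$. Taking $0\le j<\ell$ and truncating in $\tau$, we get a negative space of dimension $2\ell-1$ for $B_\eps$. It is supported in an annulus which shrinks to $y$.

\smallskip
The spaces attached to different points $y$ have disjoint supports. They are $B_\eps$-orthogonal to the functions $G_\eps$, because $L_\eps G_\eps=0$ on these supports. The lemma follows.
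\end{proof}

\begin{proposition}\label{P-step}
Assume that $\fL$ has an admissible pair whose stream function has at least $K$ global minima. Then there is a marked operator $\fL'$ such that
\begin{gather*}
w(\fL')\ge w(\fL)+K,\qquad \dim\cK(\fL')\ge\dim\cK(\fL)-4\gamma,\\
\ind\fL'+w(\fL')\le\ind\fL+w(\fL)+4\gamma.
\end{gather*}
\end{proposition}

\begin{proof}
Normalize $\min W=0$ and take $\fL'=\fL_W$. A point $y\in Y$ raises the weight by $2\ell_y-1$ if $y\notin X$, and by $2(\ell_y-d_y)$ if $y\in X$. In both cases the increase lies between $1$ and $2\ell_y-1$. Apply Lemmas~\ref{L-ker} and \ref{L-lim}.
\end{proof}

\section{The Estimate $\mult(\lambda_k)\le k+16b+C\gamma\log(2+k/\gamma)$}\label{S-up}

\subsection{Stream functions with many minima}

\begin{proposition}\label{P-top}
Let $K\ge0$ be an integer, and let $N$ be a power of $2$ with $N\ge6K+2\gamma+b+1$. If $\dim\cK(\fL)\ge w(\fL)+3N+2$, then $\fL$ has an admissible pair whose stream function has more than $K$ global minima.
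\end{proposition}

\begin{proof}
Let $w=w(\fL)$ and $n=w+3N+2$. Fix a subspace $U\subset\cK(\fL)$ of dimension $n$, with an inner product and unit sphere $\mathbb S$. By Lemma~\ref{L-codim}, for each $x\in X$ there is a linear map $J_x:U\to\R^{2d_x+1}$ whose kernel consists of the functions of order $>d_x$ at $x$. Condition (A1) says that $J_xu$ and $J_xv$ are linearly dependent.

Let $\cY\subset\mathbb S\times\mathbb S$ be the compact set of orthonormal admissible pairs. Let $W_{u,v}$ be the stream function with mean zero. It is the restriction of a linear function of $u\wedge v$ with values in $C^0(M)$. So it is continuous on $\cY$, and odd in each of $u$ and $v$. Assume, by contradiction, that every $W_{u,v}$ has at most $K$ global minima. Since $W_{u,-v}=-W_{u,v}$, it also has at most $K$ global maxima.

\smallskip\noindent\emph{Step 1. An odd map without zeros.}
There is a smooth map $\Psi:M\to\R^{6K}$ such that $\sum c_j\Psi(x_j)\ne0$ for any $2K$ distinct interior points $x_j$ and any $c\in\R^{2K}\setminus\{0\}$. Indeed, take a finite-dimensional space of smooth functions which interpolates arbitrary values at any $2K$ points. Up to scaling, the functionals $\sum c_j\delta_{x_j}$ depend on $6K-1$ parameters. By Sard's theorem, none of them annihilates a generic $6K$-tuple of such functions.

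Let $\mu_t^\pm$ be the probability measures proportional to $e^{\pm tW_{u,v}}dA$, and let
\[
\Phi_t(u,v)=\int\Psi\,d\mu^+_t-\int\Psi\,d\mu^-_t.
\]
For large $t$, $\Phi_t$ has no zero on $\cY$. Otherwise, choose zeros $(u_j,v_j)\to(u,v)$ with $t_j\to\infty$. The stream functions converge uniformly. Along a subsequence, the measures $\mu^\pm_{t_j}$ therefore converge to probability measures carried by the maxima and by the minima of $W_{u,v}$. These two sets are disjoint, and each has at most $K$ points. This contradicts the choice of $\Psi$.

Fix such a $t$. Extend $\Phi_t$ continuously to $\mathbb S\times\mathbb S$, and symmetrize the extension so that it is odd in each variable. Let $\Theta:\mathbb S\times\mathbb S\to\R^N$ have as components $\Phi_t$, the inner product of $u$ and $v$, the $2\gamma$ periods of $\omega(u,v)$, the $b$ integrals in (A3), and zeros to fill up. Then $\Theta$ is odd in each variable, and
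\begin{equation}\label{E-no}
\Theta(u,v)\ne0\quad\text{whenever $J_xu$ and $J_xv$ are dependent for all $x\in X$.}
\end{equation}

\smallskip\noindent\emph{Step 2. Distributing the conditions.}
Let $r$ be the number of points of $X$ with $d_x=1$. List the other points of $X$ so that their weights $w_i=2d_{x_i}-1$ satisfy $w_1\ge w_2\ge\dots\ge3$. We shall impose $J_{x_i}u=0$ for odd $i$, and $J_{x_i}v=0$ for even $i$. The point $x_i$ contributes $w_i+2$ equations, and $w_i+2\le w_{i-1}+w_i$ for $i\ge2$. The total numbers $n_1$ and $n_2$ of equations on $u$ and on $v$ thus satisfy
\[
n_1,\,n_2\le w-r+2.
\]
Let $r'$ be the multiple of $2N$ with $r\le r'<r+2N$. Let $I_1,\dots,I_{r'}:U\to\R^3$ be the $r$ maps $J_x$ with $d_x=1$, followed by zero maps.

\smallskip\noindent\emph{Step 3. A Stiefel--Whitney class.}
Let $\tau',\tau''$ be the two tautological line bundles over $\mathbb P(U)\times\mathbb P(U)$, with Stiefel--Whitney classes $\xi,\eta$. Let $P$ be the fiber product of $r'$ copies of the projective bundle $\mathbb P(\tau'\oplus\tau'')$. Let $\tau_1,\dots,\tau_{r'}$ be its tautological line bundles, with classes $\zeta_1,\dots,\zeta_{r'}$. By the projective bundle theorem,
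\[
H^*(P;\F_2)=\F_2[\xi,\eta,\zeta_1,\dots,\zeta_{r'}]\big/\big(\xi^n,\ \eta^n,\ (\zeta_i+\xi)(\zeta_i+\eta)\big).
\]

The equations of Step~2 define sections of $n_1$ copies of $\tau'$ and $n_2$ copies of $\tau''$. The map $\Theta$ defines sections of $N$ copies of $\tau'\otimes\tau''$. Composing the sum map $\tau'\oplus\tau''\to U$ with $I_i$ gives a section of $\operatorname{Hom}(\tau_i,\R^3)$. Where this section vanishes, $I_iu$ and $I_iv$ are dependent. By \eqref{E-no}, all these sections have no common zero. Hence
\[
\xi^{n_1}\eta^{n_2}(\xi+\eta)^N\prod_i\zeta_i^3=0.
\]
Now $\zeta_i^3=(\xi^2+\xi\eta+\eta^2)\zeta_i+\xi\eta(\xi+\eta)$. Taking the coefficient of $\zeta_1\cdots\zeta_{r'}$, we get
\begin{equation}\label{E-class}
\xi^{n_1}\eta^{n_2}(\xi^N+\eta^N)(\xi^2+\xi\eta+\eta^2)^{r'}=0\quad\text{in }\F_2[\xi,\eta]/(\xi^n,\eta^n).
\end{equation}

The last factor is a polynomial in $\xi^{2N}$ and $\eta^{2N}$. It is symmetric and takes the value $1$ at $\xi=\eta=1$, so it contains $\xi^{r'}\eta^{r'}$. It does not contain $\xi^{r'+N}\eta^{r'-N}$. The left-hand side of \eqref{E-class} therefore contains the monomial $\xi^{n_1+r'+N}\eta^{n_2+r'}$. Both exponents are at most $w+3N+1<n$, a contradiction.
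\end{proof}

\subsection{Proof of Theorem~\ref{T-up}}

Let $m=\mult(\lambda_k)$, and let $p\le k-1$ be the number of eigenvalues smaller than $\lambda_k$. Put $c=2\gamma+b+1$. Let $\fL_0$ be the operator $-\Delta+V-\lambda_k$, with $X=\emptyset$. We construct marked operators $\fL_j$ such that
\begin{equation}\label{E-it}
\dim\cK(\fL_j)\ge m-4\gamma j,\qquad \ind\fL_j+w(\fL_j)\le p+4\gamma j.
\end{equation}
Put $D_j=m-4\gamma j-w(\fL_j)$, and suppose that $D_j\ge16c$. Let $N$ be the largest power of $2$ with $3N+2\le D_j$. Then $N>(D_j-2)/6>c$. The integer $K=\lfloor(N-c)/6\rfloor$ satisfies
\[
K+1>\frac{N-c}6>\frac{D_j-8c}{36}\ge\frac{D_j}{72}.
\]
Propositions~\ref{P-top} and \ref{P-step} provide $\fL_{j+1}$ satisfying \eqref{E-it}, with $D_{j+1}\le\frac{71}{72}D_j$.

The process therefore reaches $D_s<16c$ after $s\le1+72\log^+(m/16c)$ steps. By \eqref{E-it}, $w(\fL_s)\le p+4\gamma s$. Since $m=D_s+w(\fL_s)+4\gamma s$, we obtain
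\begin{equation}\label{E-final}
m<p+16c+8\gamma+576\,\gamma\log^+\frac{m}{16c}.
\end{equation}

For $\gamma=0$ this gives $m\le k+16b+14$. For $\gamma\ge1$, put $t=m/16c$. Dividing \eqref{E-final} by $16c\ge32\gamma$ gives $t\le k/32\gamma+5/4+18\log^+t$. As $18\log^+t\le t/2+50$, we find $t\le k/16\gamma+103$, and hence $\log^+t\le7\log(2+k/\gamma)$. Inserting this in \eqref{E-final} proves Theorem~\ref{T-up}, with $C=4200$. \qed

\section{Eigenvalues of High Multiplicity}\label{S-low}

\subsection{From graphs to surfaces}

A \emph{graph form} on a finite graph is a quadratic form
\[
Q(z)=\sum_{e=aa'}c_e(z_a-z_{a'})^2+\sum_at_az_a^2,\qquad c_e>0,\quad t_a\in\R.
\]
It is \emph{stable} if every quadratic form on $\ker Q$ is the restriction of a variation of the coefficients $c_e,t_a$. The next lemma is a version of Colin de Verdi\`ere's method \cite{CdV}.

\begin{lemma}\label{L-tr}
Assume that a graph embedded in a closed surface $M$ carries a stable graph form $Q$ of index $p$ and nullity $n\ge1$. Then $\mult(\lambda_{p+1})=n$ for some metric and potential on $M$.
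\end{lemma}

\begin{proof}
Thicken the vertices into disks $D_a$ and the edges into bands $R_e$. Choose a metric in which each band is a flat unit square, attached along two opposite sides. Let $\chi_a,\chi_e$ be cutoff functions equal to $1$ on $D_a,R_e$, and supported in their $\eps^2$-neighborhoods. Let $m_a$ be a smooth probability density supported in $D_a$. Define
\[
\sigma=\eps+\frac1\eps\sum_a\chi_a+\sum_ec_e\chi_e,\qquad
\mathcal Q_\eps(F)=\int_M\Big(\sigma|dF|^2+\sum_at_am_aF^2\Big)dA.
\]
Multiplying $F$ by $\sqrt\sigma$ turns $\mathcal Q_\eps$ into the form of a smooth Schr\"odinger operator.

Put $z_a=\int Fm_a$. For small $\eps$, Poincar\'e's inequality shows that $\mathcal Q_\eps$ is coercive on $\{z=0\}$. So $\mathcal Q_\eps$ has the same index and nullity as the form $Q_\eps(z)$ obtained by minimizing over $F$ with $z$ fixed.

We claim that $Q_\eps\to Q$, locally uniformly in the coefficients. A Lipschitz function which is constant on the disks and linear on the bands gives $Q_\eps(z)\le Q(z)+C\eps|z|^2$. Conversely, let $\delta^2=\sum_a\int_{D_a}|dF|^2$. The mean of $F$ on a side of a band attached to $D_a$ is $z_a+O(\delta)$, and $\int F^2m_a=z_a^2+O(\delta^2)$. Hence
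\[
\mathcal Q_\eps(F)\ge Q(z)+\delta^2/\eps-C\delta|z|-C\delta^2\ge Q(z)-C'\eps|z|^2,
\]
and the claim follows.

A form near $Q$ has index $p$ and nullity $n$ as soon as its Schur complement on $\ker Q$ vanishes. By stability, on a suitable small ball of coefficients, the Schur complement of the graph form is a diffeomorphism onto a neighborhood of $0$. By Brouwer degree, the Schur complement of $Q_\eps$ has a zero in this ball when $\eps$ is small.
\end{proof}

\subsection{Stabilizing a graph form}

Call a matching of a graph $H$ \emph{free} for a graph form $Q_H$ if the elements of $\ker Q_H$ take arbitrary values at its endpoints. The form $Q_H$ need not be stable.

\begin{proposition}\label{P-con}
Let $H$ be a graph with at most $\gamma$ edges. Assume that it carries a graph form $Q_H$ of index $j$ with a free matching of $r$ edges. If $k\ge j+1$ and $N:=k-1-j+r\ge3$, then $\mb(\gamma,k)\ge N$.
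\end{proposition}

\begin{proof}
Consider a connected graph $\Gamma$ drawn in a disk, with boundary vertices $x_1,\dots,x_N$ in cyclic order and conductances $c_e>0$. Its \emph{response} is the quadratic form on $\R^N$ giving the energy of the harmonic extension of boundary values. By \cite{CGV,CIM}, one can choose $\Gamma$ so that the responses fill an open subset of the forms which contain the constants in their kernel. By Sard's theorem, we may fix conductances at which the response map is a submersion.

Let $\Gamma^*$ be the dual graph. Its boundary vertex $y_i$ is the face between $x_i$ and $x_{i+1}$, with indices taken modulo $N$. We also write $x_i,y_i$ for the values of a function $z$ at these vertices. With dual edges $e^*$ suitably oriented, summation by parts gives $\sum_e\nabla_ez\,\nabla_{e^*}z=\sum_ix_i(y_i-y_{i-1})$. Hence the discrete Cauchy--Riemann form
\[
P(z):=\sum_ec_e\big(\nabla_ez-c_e^{-1}\nabla_{e^*}z\big)^2+y_1^2
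\]
can be written
\[
P(z)=\sum_ec_e(\nabla_ez)^2+\sum_ec_e^{-1}(\nabla_{e^*}z)^2-2\sum_ix_iy_i+2\sum_ix_iy_{i-1}+y_1^2.
\]
The kernel of $P\ge0$ consists of the harmonic functions on $\Gamma$, paired with their conjugates normalized by $y_1=0$. It is parametrized by $(x_1,\dots,x_N)\in\R^N$. Varying the conductances of $\Gamma$ alone, and the coefficients of the $x_i^2$, produces every quadratic form on $\ker P$.

Draw $\Gamma$ in one hemisphere, the mirror image of $\Gamma^*$ in the other, and the cycle $x_1y_1x_2y_2\cdots$ between them. On this planar graph, $P$ fails to be a graph form only because of the $N$ terms $+2x_iy_{i-1}$. We correct these terms in two ways.

\noid For $i\le r$, identify $x_i$ and $y_{i-1}$ with the endpoints of the $i$th edge of the free matching. Choose a set $S$ of other vertices of $H$ so that restriction maps $\ker Q_H$ bijectively onto $\R^{2r}\times\R^S$. Consider the form
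\[
TQ_H+P',\qquad P'=P+\sum_{a\in S}z_a^2\ge0,
\]
where $Q_H$ is viewed as a form in all the variables. For large $T$, the coefficient of $x_iy_{i-1}$ is negative for $i\le r$. The space $K_0=\ker Q_H\cap\ker P'$ restricts bijectively onto $\ker P$, and $P'$ is positive definite on $\ker Q_H/K_0$. So, for large $T$, the form has index $j$ and kernel $K_0$.

\noid For $i>r$, subdivide the edge $x_iy_{i-1}$ by a new vertex $s_i$, and subtract $(s_i+x_i+y_{i-1})^2$. This cancels the term $2x_iy_{i-1}$ and gives negative coefficients to the two new edges. It raises the index by one, and extends the elements of the kernel by $s_i=-x_i-y_{i-1}$.

\smallskip
We obtain a stable graph form of index $j+N-r=k-1$ and nullity $N$. Its graph embeds in genus $\gamma$, using one handle for each edge of $H$. Apply Lemma~\ref{L-tr}.
\end{proof}

\subsection{Proof of Theorem~\ref{T-low}}

\emph{Assertion (i).} On the complete graph $K_5$, the form $-(\sum z_a)^2$ is a graph form of index $1$. Any two disjoint edges form a free matching. Apply Proposition~\ref{P-con} to $j=\min\{\lfloor\gamma/10\rfloor,k-1\}$ disjoint copies, with $r=2j$.

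\smallskip
For Assertion~(ii) we use the following lemma, whose proof adapts an argument of van der Holst \cite{vdH}.

\begin{lemma}\label{L-match}
Let $H$ be a connected $D$-regular graph with adjacency matrix $A$. Let $\lambda$ be the second largest eigenvalue of $A$, and let $\mu$ be its multiplicity. Then $Q_H=\lambda I-A$ has a free matching with at least $(\mu-D)/2$ edges.
\end{lemma}

\begin{proof}
Take a maximal free matching, with $r$ edges. Let $K'$ be the subspace of $\ker Q_H$ vanishing at its endpoints, so that $\dim K'=\mu-2r$. Let $C_1,\dots,C_s$ be the components of the subgraph induced on the vertices where $K'$ does not vanish identically. By maximality, the evaluations at adjacent vertices of $C_i$ are proportional on $K'$. Hence $\dim K'\le s$. It remains to show that $s\le D$, and we may assume $s\ge2$.

Restricting an element of $K'$ to $C_i$ shows that $\lambda$ is an adjacency eigenvalue of $C_i$. The positive Perron vector $p_i$ of $C_i$ thus satisfies $Q_H(p_i)\le0$. For $i\ne1$, choose $c>0$ so that $p_1-cp_i$ is orthogonal to the constants. Since $Q_H(p_1-cp_i)\le0$, this vector lies in $\ker Q_H$. Let $a\notin C_1$ be a vertex adjacent to $C_1$. It belongs to no $C_i$, and the eigenvalue equation at $a$ shows that it is adjacent to every $C_i$. Hence $s\le D$.
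\end{proof}

\noindent\emph{Assertion (ii).} Let $q$ be a prime and $2\le d\le q$. Let $H$ be the Cayley graph of $\F_q^d$ with connection set
\[
\{t(1,s,\dots,s^{d-1})\mid t\in\F_q\setminus\{0\},\ s\in\F_q\}.
\]
It is the point graph of a Wenger graph, whose spectrum is computed in \cite{CLL}. Its degree is $D=q(q-1)$, and it has at most $q^{d+2}$ edges.

The characters of $\F_q^d$ correspond to the polynomials over $\F_q$ of degree $<d$. A polynomial with $i$ distinct roots in $\F_q$ gives the eigenvalue $q(i-1)$. Hence $H$ is connected, $\lambda=q(d-2)$, the form $Q_H$ has index $1$, and
\[
\mu=(q-1)\binom q{d-1}\ge\frac{q^d}{2\,d^{\,d}}.
\]
For large $\gamma$, take $d=\lfloor\sqrt{\log\gamma/\log\log\gamma}\rfloor$, and a prime $q$ between $\frac12\gamma^{1/(d+2)}$ and $\gamma^{1/(d+2)}$. Then $d\le q$, the graph $H$ has at most $\gamma$ edges, and
\[
\log(\gamma/\mu)\le(d+3)\log2+2\log q+d\log d=O\big(\sqrt{\log\gamma\,\log\log\gamma}\,\big).
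\]
Since $D=\gamma^{o(1)}$, Lemma~\ref{L-match} and Proposition~\ref{P-con}, with $j=1$, give the result. \qed

\section{Further Questions}\label{S-fr}

The logarithm in Theorem~\ref{T-up} counts the transformations used in Section~\ref{S-up}. Each of them removes only a fixed fraction of the deficit $D_j$, at a cost of $8\gamma$. For $k$ comparable to $\gamma$, our two theorems already show that $\mb(\gamma,k)-k$ has order exactly $\gamma$. This suggests the following statement, which we could not prove.

\begin{conjecture}
There is an absolute constant $C$ such that $\mb(\gamma,k)\le k+C\gamma$ for all $\gamma\ge1$ and $k\ge1$.
\end{conjecture}

Orientability is essential to our argument. On a non-orientable surface a stream function is a section of the orientation bundle. It must then vanish somewhere, and the Moutard transformation is singular. We do not know whether the leading term is $k$ on the projective plane.

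\end{document}
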